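# Explicit maximally recoverable tensor codes and higher-order MDS codes over fields of size $n^{O(k)}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** For any fixed number of rows, we construct in deterministic polynomial time maximally recoverable tensor codes with $n$ columns and $b$ checks per row, over fields of size $n^{O(b)}$. We also obtain $[n,k]$ higher-order MDS codes of any fixed order $\ell$, and codes that meet the generalized Singleton bound exactly, over fields of size $n^{O_\ell(\min(k,n-k))}$. The best previous explicit construction needed size $n^{(\ell k)^{O(\ell k)}}$, and size $\binom{n-2}{k-1}-1$ is necessary. With an $\varepsilon$ loss in decoding radius, the method gives explicit linear codes with optimal list size over fields of polynomial size. The main tool is a descent argument for modules over a skew polynomial ring.

## 1. Introduction

### 1.1 The problem and previous results

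An $(m,n,a,b,h)$ *grid code* [GHK+] is a linear space of $m\times n$ arrays. Every column satisfies the same $a$ parity checks, every row satisfies the same $b$ checks, and there are $h$ further global checks. For $h=0$ it is a *tensor code*. A set of cells is *correctable* if it supports no nonzero codeword. The code is *maximally recoverable* (MR) if it corrects every set that some code with the same parameters and characteristic corrects.

The basic problem is to construct MR codes explicitly over small fields. The case $b=0$ is that of local reconstruction codes, for which Gopi and Guruswami [GG] used skew polynomials to obtain field size $O(\max(m,n))^{\min(h,m-a)}$. Nothing comparable was known with general row checks, even for three rows and $a=1$. For $a=b=1$, see [BDG2].

The obstacle is the construction of *higher-order MDS codes* [BGM1, Ro]. For a $k\times n$ matrix $G$, let $G_S$ be the span of the columns indexed by $S$. The code generated by $G$ is $\mathrm{MDS}(\ell)$ if, for all $S_1,\dots,S_\ell$ of size at most $k$, the dimension of $G_{S_1}\cap\dots\cap G_{S_\ell}$ is the same as for a generic matrix. We use two known equivalences.

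* **(E1)** A tensor code whose column code is the single parity check code of length $m$ is MR if and only if its row code is $\mathrm{MDS}(m)$ [BGM1].
* **(E2)** The dual of an $[n,k]$ code is $\mathrm{MDS}(L+1)$ if and only if the code meets the generalized Singleton bound for all list sizes $L'\le L$ [BGM2]. This means that $\sum_{i=0}^{L'}d(c_i,y)>L'(n-k)$ for every word $y$ and all distinct codewords $c_0,\dots,c_{L'}$.

The known bounds for $[n,k]$-$\mathrm{MDS}(\ell)$ codes with $\ell\ge3$ are as follows.

| Source | Field size | Type |
|---|---|---|
| [ST], $\ell=3,4$ | $2^{k^n}$, $2^{(3k)^n}$ | explicit |
| [Ro], $\ell=3$ | $n^{k^{2k}}$ | explicit |
| [BDG1] | $n^{(\ell k)^{O(\ell k)}}$ | explicit |
| [BGM1, BGM2] | $n^{O(\ell\min(k,n-k))}$ | random |
| [BDG1] | $\binom{n-2}{k-1}-1$ | lower bound |
| **This paper** | $n^{O_\ell(\min(k,n-k))}$ | **explicit** |

Better explicit bounds were known for small fixed dimensions [BDG1, D3]. At constant rate, the explicit fields remained doubly exponential (see also the account in [DRS]), so even one symbol had exponentially many bits. Brakensiek, Dhar and Gopi [BDG1] asked for an explicit construction matching the random bound.

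### 1.2 Results

Fix a prime $p$. All fields have characteristic $p$, constants may depend on $p$, and $n\ge2$.

**Theorem 1.** Fix $m$. For all $0\le a\le m$ and $1\le b\le n$, an MR $(m,n,a,b,0)$ tensor code over a field of size $n^{O_m(b)}$ can be constructed in deterministic time $n^{O_m(1)}$. For $h\le mn$, the same holds for MR $(m,n,a,b,h)$ grid codes, with field size $n^{O_m(b(b+h))}$.

**Theorem 2.** Fix $\ell\ge2$. For all $1\le k<n$, one can construct in deterministic polynomial time, over fields of size $n^{O_\ell(\min(k,n-k))}$:

1. an $[n,k]$-$\mathrm{MDS}(\ell)$ code;
2. an $[n,k]$ code meeting the generalized Singleton bound for all list sizes below $\ell$.

For $\ell\ge3$ and $\min(k,n-k)\ge2$, the lower bound shows that the number of bits per symbol is optimal up to a factor $O_\ell(\log n)$. It is optimal up to a constant factor if also $\min(k,n-k)\le n^{1-\Omega(1)}$.

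If exactness is relaxed, polynomial-size fields suffice.

**Theorem 3.** Fix $L\ge1$ and $0<\varepsilon<1$. For all large $n$ and all $1\le k\le n$, one can construct in deterministic polynomial time an $\mathbb F_q$-linear $[n,k]$ MDS code, with $q\le n^{\mathrm{poly}(L/\varepsilon)}$ a power of 2, such that
$$\sum_{i=0}^{L}d(c_i,y)>L(n-k-\varepsilon n)$$
for every word $y$ and all distinct codewords $c_0,\dots,c_L$.

This tradeoff was known for folded Reed–Solomon, multiplicity and expander-based codes [CZ, JMST]. Those codes are linear only over a subfield of the alphabet. Reed–Solomon codes over prime fields reach capacity with polynomial list size [BCP+], and explicit capacity-achieving Reed–Solomon codes over large extension fields are reported in [LCL]. I know of no earlier explicit code with the tradeoff of Theorem 3 that is linear over an alphabet of polynomial size.

**Limitations.** The constants in Theorems 1 and 2 are doubly exponential in $m$ and $\ell$. So the question of [BDG1] is answered up to the dependence of the exponent on $\ell$. The field size of MR local reconstruction codes is not improved.

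### 1.3 The general statement

Let $\mathbb F$ be a finite field. A *pattern* is a sequence $W=(W_1,\dots,W_n)$ of subspaces of $\mathbb F^\ell$. Its *types* are the distinct nonzero subspaces that occur in it. Let $G$ be a $k\times n$ matrix with columns $g_j$ over an extension $K$ of $\mathbb F$, and put
$$\operatorname{rk}(W,G)=\dim_K\operatorname{span}\{w\otimes g_j: j\in[n],\ w\in W_j\}.$$
Let $\operatorname{rk}_k(W)$ be the value when the entries of $G$ are independent indeterminates. This is the largest possible value.

Call $G$ *$(\ell,T)$-generic over $\mathbb F$* if $\operatorname{rk}(W,G)=\operatorname{rk}_k(W)$ for every pattern in $\mathbb F^\ell$ with at most $T$ types.

**Theorem 4.** For all $\ell,T$ there is a constant $C$ with the following property. Given $1\le k\le n$ and a field $\mathbb F$ with $|\mathbb F|\ge Cn$, one can construct, in deterministic time polynomial in $|\mathbb F|$, an $(\ell,T)$-generic $k\times n$ matrix over an extension of $\mathbb F$ of degree at most $Ck$.

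We start with a Moore matrix whose evaluation points are Vandermonde vectors, as in [GG]. We write these vectors in a normal basis with a particular ordering. The ordering gives the linear system of each pattern an extra approximate symmetry.

A large loss of rank then produces a subspace with an exact symmetry, and this subspace descends to the commutative ring $\mathbb F[t]$. Counting roots there bounds the loss by a constant (Sections 2 and 3). One explicit perturbation of constant rank then removes the loss for all patterns at once (Section 4).

The use of an invariant subspace is modeled on Wronskian arguments such as Shidlovsky's lemma. The perturbation uses a structured version of a rank condenser.

## 2. Descent for skew polynomial modules

Let $K/\mathbb F$ have degree $N$, with Frobenius automorphism $\sigma$. Let $R=K[t;\sigma]$ be the skew polynomial ring, in which $t\lambda=\sigma(\lambda)t$. It contains the commutative ring $A=\mathbb F[t]$, and $t^N$ is central.

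Inverting the nonzero elements of $\mathbb F[t^N]$ gives a domain $\mathbb D$ of finite dimension over $\mathbb F(t^N)$. Hence $\mathbb D$ is a division ring. It contains $\mathbb F(t)$.

For $\eta\in\mathbb F^*$, let $K_\eta$ be $K$ with the left $R$-module structure $t\cdot x=\eta\sigma(x)$. Fix a set of $\eta$'s with distinct $N$-th powers. These represent distinct conjugacy classes in the sense of [GG]. Put $\mathcal V=\bigoplus_\eta K_\eta$. Then
$$R\longrightarrow\prod_\eta\operatorname{End}_{\mathbb F}(K_\eta)\quad\text{is surjective.}\tag{1}$$
For a single $\eta$ this holds because $1,\sigma,\dots,\sigma^{N-1}$ is a $K$-basis of $\operatorname{End}_{\mathbb F}(K)$. Polynomials in $t^N$ separate the factors, since $t^N$ acts on $K_\eta$ as $\eta^N$.

Choose evaluation points $\beta_j\in K_{\eta_j}$ and let $G=(t^i\beta_j)_{0\le i<k,\ j\in[n]}$. To a pattern $W$ attach the left $R$-module of row vectors
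$$M=\{F\in R^\ell:\ (Fw)\beta_j=0\text{ for all }j\text{ and all }w\in W_j\}.$$
Write $M_{<d}$ for its elements of degree less than $d$. The coefficients of a vector $F$ of degree less than $k$ define a linear functional on $K^\ell\otimes K^k$, whose value at $w\otimes g_j$ is $(Fw)\beta_j$. Therefore
$$\operatorname{rk}(W,G)=k\ell-\dim_K M_{<k}.\tag{2}$$

We need the standard notion of a reduced basis.

**Lemma 5.** Every left submodule $M\subseteq R^\ell$ has an $R$-basis $F_1,F_2,\dots$, of size at most $\ell$ and with degrees $d_1\le d_2\le\cdots$, such that $\{t^eF_i:e+d_i<d\}$ is a $K$-basis of $M_{<d}$ for every $d$.

*Proof.* Write an element of degree $d$ as $t^dv+(\text{lower terms})$ with $v\in K^\ell$. The vectors $v$ that arise from $M$, together with $0$, form a subspace $L_d$. Left multiplication by $t$ shows that $L_d\subseteq L_{d+1}$. Choose a basis adapted to this chain and lift each basis vector to $M$ in the first degree where it occurs. The claim follows by induction on $d$. ∎

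For a matrix $B$ over $A$, let $\operatorname{ht}B$ be the sum of the degrees of its rows. Every minor of $B$ has degree at most $\operatorname{ht}B$.

**Proposition 6 (descent).** Let $\Lambda\in A$ satisfy $\mathbb F(t^N,\Lambda)=\mathbb F(t)$. Suppose that for every $F\in M$ there is a nonzero $u\in R$ with
$$uF\Lambda\in M\qquad\text{and}\qquad\deg u+\deg\Lambda\le s.$$
If $M_{<k}\ne0$, then there are $1\le r\le\ell$ and an $r\times\ell$ matrix $B$ over $A$ with the following properties. The matrix $B(0)$ has rank $r$, all entries of $B$ have degree less than $k+\ell s$, and
$$\operatorname{ht}B+\dim_{\mathbb F}\mathcal Z\ \le\ rk-\dim_KM_{<k}+s\binom r2,\tag{3}$$
where $\mathcal Z=\operatorname{span}_{\mathbb F}\{(Bw)\beta_j: j\in[n],\ w\in W_j\}\subseteq\mathcal V^r$.

*Proof.* Take a reduced basis of $M$, and set $d_i=\infty$ beyond its last element. Let $r_0\ge1$ be the number of $d_i$ below $k$. Let $r\ge r_0$ be least with $d_{r+1}>d_r+s$. Then $d_i\le k-1+(i-1)s$ for $i\le r$. Since $\dim M_{<k}=\sum_{i\le r_0}(k-d_i)$, we get
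$$\sum_{i\le r}d_i\le rk-\dim M_{<k}+s\binom r2.\tag{4}$$

*An invariant subspace.* Put $M'=\sum_{i\le r}RF_i$ and $\mathcal E=\sum_{i\le r}\mathbb DF_i$. The module $M'$ contains every element of $M$ of degree at most $d_r+s$. By hypothesis it therefore contains $u_iF_i\Lambda$ for some $u_i\ne0$, for each $i\le r$. Hence $\mathcal E\Lambda\subseteq\mathcal E$.

The set $\{\phi\in\mathbb F(t):\mathcal E\phi\subseteq\mathcal E\}$ is a ring containing $\Lambda$ and the central field $\mathbb F(t^N)$. Since $\Lambda$ is algebraic over that field, this ring is all of $\mathbb F(t)$. In particular, $t\mathcal Et^{-1}\subseteq\mathcal E$.

*Descent.* Conjugation by $t$ applies $\sigma$ to every coefficient. So the $K$-space $P=\mathcal E\cap R^\ell$ is $\sigma$-stable. By Galois descent, $P=K\otimes_{\mathbb F}P_0$, where $P_0=\mathcal E\cap A^\ell$.

Let the rows of $B$ be a reduced basis of the $A$-module $P_0$ (Lemma 5 with $K=\mathbb F$). They are also a reduced basis of $P$, so there are $r$ of them. Their degrees are at most $d_r<k+\ell s$, because $P$ contains the $r$ independent vectors $F_1,\dots,F_r$.

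If $\lambda B(0)=0$ for a nonzero $\lambda\in\mathbb F^r$, then $t^{-1}\lambda B$ lies in $P_0$ but not in the $A$-span of the rows of $B$. So $B(0)$ has rank $r$.

*Counting.* Comparing $\dim P_{<d}$ with $\dim M'_{<d}$ for large $d$ gives
$$\dim_KP/M'=\sum_{i\le r}d_i-\operatorname{ht}B.$$
Choose a basis $\zeta_1,\dots,\zeta_\rho$ of $\mathcal Z$ among the vectors $(Bw)\beta_j$. Each lies in $K_\eta^r$ for a single $\eta$. Consider the $K$-linear map
$$P\to K^\rho,\qquad uB\mapsto(u\cdot\zeta_i)_{i\le\rho}\qquad(u\in R^r).$$
It vanishes on $M'$, and it is surjective by (1). Hence $\rho\le\sum_{i\le r}d_i-\operatorname{ht}B$. Together with (4), this proves (3). ∎

## 3. A matrix whose rank is generic up to a constant

### 3.1 Reduction to square patterns

Call a pattern *square* if $\sum_j\dim W_j=\operatorname{rk}_k(W)=k\ell$. A square pattern has at most $k\ell$ nonzero $W_j$.

**Lemma 7.** Suppose a $k\times(n+k\ell)$ matrix has rank $k\ell$ on every square pattern with at most $D=2^\ell T+\ell$ types. Then its first $n$ columns form an $(\ell,T)$-generic matrix.

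*Proof.* Let $W$ have at most $T$ types, and fix a basis of each type. For generic columns $g_j$, choose a maximal independent set of vectors $w\otimes g_j$ with $w$ in the fixed basis of $W_j$. The chosen vectors $w$ span a subpattern with at most $2^\ell T$ types.

While the generic rank is below $k\ell$, append a new generic column $g$. Some coordinate vector $\mathbf e_\alpha\in\mathbb F^\ell$ has $\mathbf e_\alpha\otimes g$ outside the current span. Give the new column the type $\langle\mathbf e_\alpha\rangle$.

After padding with zero subspaces, we have a square pattern with at most $D$ types. Full rank on this pattern implies that the $\operatorname{rk}_k(W)$ chosen vectors remain independent. ∎

Throughout Sections 3 and 4, we rename $n+k\ell$ as $n$, and $W$ is a square pattern with at most $D$ types.

### 3.2 The base matrix

Define the following constants, which depend only on $\ell$ and $D$:
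$$s=\ell+D,\qquad \delta=s\binom\ell2,$$
$$D_1=\ell(\ell^2+1)\delta+\ell^2(D+2)+1,\qquad D_2=\ell\delta+\ell^2\big(D+2+(D_1+2)^2\big)+1.$$
Let $N$ be the least integer that is at least $k+\ell s+Dk\ell$ and is coprime to $DD_1D_2$. Then $N=O_{\ell,D}(k)$.

Let $K/\mathbb F$ have degree $N$, and let $\theta$ generate a normal basis. We use only the class $\eta=1$, so $t$ acts as $\sigma$. No nonzero polynomial in $A$ of degree less than $N$ annihilates $\theta$.

Choose distinct $c_1,\dots,c_n\in\mathbb F$ with $c_j^N\ne1$. This is possible when $|\mathbb F|\ge n+N$. For $E\in\{D,D_1,D_2\}$ define $\gamma_E\in K^n$ by
$$\gamma_{E,j}=(\sigma^E-c_j)^{-1}\theta=\frac1{1-c_j^N}\sum_{i=0}^{N-1}c_j^{\,N-1-i}\,\sigma^{Ei}(\theta).$$
Since $\gcd(E,N)=1$, these are scaled Vandermonde vectors in a basis of $K$. So any $N$ entries of $\gamma_E$ are independent over $\mathbb F$.

Let $X=\operatorname{diag}(c_1,\dots,c_n)$, let $\mathbf 1$ be the all-ones vector, and let $R$ act on $K^n$ coordinatewise. The operators $X$ and $\sigma$ commute, and
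$$X(f\gamma_E)=(ft^E)\gamma_E-(f\theta)\mathbf 1\qquad(f\in R).\tag{5}$$

The **base matrix** $G$ has rows $\gamma_D,\sigma\gamma_D,\dots,\sigma^{k-1}\gamma_D$. By the Moore determinant, any $k$ of its columns are independent.

**Proposition 8.** $\operatorname{rk}(W,G)\ge k\ell-\delta$.

*Proof.* Apply Section 2 with $\beta_j=\gamma_{D,j}$ and $\Lambda=t^D$. We have $\mathbb F(t^N,t^D)=\mathbb F(t)$.

Let $F=(f_1,\dots,f_\ell)\in M$. Solving $\ell$ linear equations in $\ell+1$ unknowns gives a nonzero $u\in R$ of degree at most $\ell$ with $u(f_\alpha\theta)=0$ for all $\alpha$. For $w\in W_j$,
$$(uFt^Dw)\beta_j=u(Fw)(c_j\beta_j+\theta)=0.$$
So the hypothesis of Proposition 6 holds. If $M_{<k}=0$ we are done by (2). Otherwise take $B$ and $\mathcal Z$ from that proposition.

For each type $W_j$, choose a subspace $W'_j$ that $B(0)$ maps isomorphically onto $B(0)W_j$. Choose also a nonzero maximal minor $\Delta_j\in A$ of $B$ restricted to $W'_j$. Make the same choices for equal types. Put
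$$W''_j=\{w\in W'_j:\ t^D-c_j\text{ divides every entry of }Bw\}.$$
Then $(t^D-c_j)^{\dim W''_j}$ divides $\Delta_j$. The polynomials $t^D-c_j$ are pairwise coprime and have degree $D$. There are at most $D$ types, and each chosen minor has degree at most $\operatorname{ht}B$. Therefore
$$\sum_j\dim W''_j\le\operatorname{ht}B.\tag{6}$$

Let $J=\{j:W_j\neq0\}$, so that $|J|\le k\ell$. Suppose $\sum_{j\in J}(Bw_j)\beta_j=0$ with $w_j\in W'_j$. Applying $\prod_{i\in J}(t^D-c_i)$ shows that every entry of
$$\sum_{j\in J}Bw_j\prod_{i\in J\setminus\{j\}}(t^D-c_i)$$
annihilates $\theta$. These entries have degree less than $k+\ell s+Dk\ell\le N$, so they are zero. Reducing modulo $t^D-c_j$ gives $w_j\in W''_j$.

With (6), this shows
$$\operatorname{ht}B+\dim\mathcal Z\ge\sum_j\dim B(0)W_j.$$
The right side is at least $rk$. Indeed, for generic $g_j$ the spaces $W_j\otimes g_j$ span the whole tensor product, and $B(0)\otimes I$ maps it onto a space of dimension $rk$.

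Now (3) gives $\dim M_{<k}\le s\binom r2\le\delta$, and (2) finishes the proof. ∎

## 4. Removing the constant loss

### 4.1 A condenser for slowly growing subspaces

For a subspace $\mathcal Y\subseteq K^n$ and $e\ge1$, put
$$\mathcal Y^{[e]}=\sum_{0\le i,j\le e}\sigma^iX^j\mathcal Y.$$
For $E\in\{D_1,D_2\}$, let $V_E$ be the matrix with the $E+E^2$ rows
$$X^j\mathbf 1\quad(0\le j<E),\qquad \sigma^i\gamma_E\quad(0\le i<E^2).$$

**Lemma 9.** If $\mathcal Y$ is supported on at most $N$ coordinates and $\dim\mathcal Y^{[E]}<E^2$, then $V_E$ is injective on $\mathcal Y$.

*Proof.* Suppose $0\ne y\in\mathcal Y$ and $V_Ey=0$. Write $\phi_i(x)=\langle\sigma^i\gamma_E,x\rangle$. The entries of $\gamma_E$ on the support of $y$ are independent over $\mathbb F$. By the Moore determinant, some $i\ge0$ has $\phi_i(y)\neq0$. Let $i_0$ be the least such index. Then $i_0\ge E^2$.

Since $y$ is orthogonal to $X^j\mathbf 1$ for $j<E$, equation (5) gives
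$$\phi_i(\sigma^dX^jy)=\sigma^d\big(\phi_{i-d+jE}(y)\big)\qquad(0\le d,j<E,\ \ i\ge E).$$
So the least $i\ge E$ with $\phi_i(\sigma^dX^jy)\ne0$ is $i_0+d-jE$. These $E^2$ indices are distinct. Hence the $E^2$ vectors $\sigma^dX^jy\in\mathcal Y^{[E]}$ are independent, a contradiction. ∎

Let $\mathcal C\subseteq K^n$ be the row space of $G$.

**Lemma 10.** For every $e\ge1$,
$$\dim\mathcal C^{[e]}/\mathcal C\le(D+2)e,\qquad \dim(\mathcal C^\perp)^{[e]}/\mathcal C^\perp\le(D+2)e,\qquad \dim\operatorname{row}(V_E)^{[e]}\le(E+2)^2e.$$

*Proof.* By (5), $\mathcal C^{[e]}$ lies in the span of the $\sigma^i\gamma_D$ with $0\le i<k+(D+1)e$ and the $X^j\mathbf 1$ with $0\le j<e$. This proves the first bound. The same argument gives $\dim\operatorname{row}(V_E)^{[e]}\le E+E^2+(E+2)e$, which implies the third.

For the second bound, consider the polynomials $f=\sum_{e\le i<k-De}f_it^i$ that satisfy $(ft^{jD})\theta=0$ for $0\le j<e$. The corresponding vectors $f\gamma_D$ form a subspace of $\mathcal C$ of codimension at most $(D+2)e$. By (5),
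$$\sigma^{-i}X^j(f\gamma_D)=(t^{-i}ft^{jD})\gamma_D\in\mathcal C\qquad(0\le i,j\le e).$$
So this subspace is orthogonal to $(\mathcal C^\perp)^{[e]}$. ∎

We transfer these bounds to spaces of solutions as follows. Let $\mathcal Q\subseteq(K^n)^\ell$ be a subspace stable under the componentwise actions of $\sigma$ and $X$, and let $\mathcal H_0\subseteq\mathcal H\subseteq K^n$ be subspaces. Let $\mathcal Y$ be spanned by all components of all elements of $\mathcal H^\ell\cap\mathcal Q$. Then $\mathcal Y^{[e]}$ lies in the span of the components of $(\mathcal H^{[e]})^\ell\cap\mathcal Q$. Therefore
$$\dim\mathcal Y^{[e]}\le\ell\dim(\mathcal H_0^\ell\cap\mathcal Q)+\ell^2\dim(\mathcal H^{[e]}/\mathcal H_0).\tag{7}$$

### 4.2 The perturbation

Let $\Pi$ be the diagonal projection of $K^n$ onto its first $k$ coordinates. It commutes with $\sigma$ and $X$, and it is injective on $\mathcal C$. Define
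$$U=G\,(V_{D_1}\Pi)^{\mathsf T},\qquad V=V_{D_2}.$$
The matrix $U$ has $n_1=D_1+D_1^2$ columns, and $V$ has $n_2=D_2+D_2^2$ rows. Neither depends on $W$.

**Proposition 11.** There is an $n_1\times n_2$ matrix $\Xi$ over an extension of $K$ with $\operatorname{rk}(W,G+U\Xi V)=k\ell$.

*Proof.* Let
$$\mathcal W=\{(y_1,\dots,y_\ell)\in(K^n)^\ell:\ (y_{1j},\dots,y_{\ell j})\in K\otimes W_j\text{ for all }j\}.$$
This space has dimension $k\ell$ and is stable under $\sigma$ and $X$.

For a $k\times n$ matrix $H$, define $\mathcal A_H:\mathcal W\to(K^k)^\ell$ by $(y_\alpha)\mapsto(Hy_\alpha)$, extending scalars when needed. Its rank is $\operatorname{rk}(W,H)$. Call $H$ *good* if $\mathcal A_H$ is invertible. By Proposition 8, the left and right kernels of $\mathcal A_G$ have dimension at most $\delta$.

**Step 1. Some $G+Z_1$ is good, with $Z_1$ supported on a set $J_0$ of at most $\ell\delta$ columns.**

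Since $W$ is square, $G+Z$ is good for some $Z$ over an extension $K'$. Then $G+\tau Z$ is good over $K'((\tau))$. Put $\mathcal O=K'[[\tau]]$.

Choose $K$-bases in which $\mathcal A_G=\operatorname{diag}(I,0)$. The zero block has size at most $\delta$. For any matrix $Z'$ over $\tau\mathcal O$, the upper left block of $\mathcal A_{G+Z'}$ is invertible over $\mathcal O$. So there are unique matrices $Y$ and $S$ over $\mathcal O$ with
$$Y=\begin{pmatrix}*\\ I\end{pmatrix},\qquad \mathcal A_{G+Z'}\,Y=\begin{pmatrix}0\\ S\end{pmatrix}.$$
Here $S$ is the Schur complement, and $G+Z'$ is good exactly when $\det S\ne0$.

Take the matrix $Y$ belonging to $Z'=\tau Z$. Its columns are elements of $\mathcal O\otimes\mathcal W$, and together they have at most $\ell\delta$ components in $\mathcal O^n$. These components lie in a direct summand $\mathcal L$ of $\mathcal O^n$ of rank at most $\ell\delta$.

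A basis of $\mathcal L$ has a maximal minor that is nonzero modulo $\tau$. So $\mathcal L$ projects isomorphically onto $\mathcal O^{J_0}$ for some set $J_0$ of size at most $\ell\delta$. Let $\pi$ be the composition $\mathcal O^n\to\mathcal O^{J_0}\cong\mathcal L$, and put $Z_1=\tau Z\pi$.

This matrix is supported on the columns $J_0$, vanishes modulo $\tau$, and agrees with $\tau Z$ on $\mathcal L$. It therefore has the same $Y$ and $S$. So $G+Z_1$ is good.

**Step 2. Some $G+UZ_2$ is good.**

Let $\mathcal Q$ consist of the tuples $(x_1,\dots,x_\ell)\in(K^n)^\ell$ with $(x_{1j},\dots,x_{\ell j})\perp W_j$ for all $j\notin J_0$. It is stable under $\sigma$ and $X$. Imposing on $\mathcal C^\ell\cap\mathcal Q$ the at most $\ell^2\delta$ conditions at $J_0$ gives the left kernel of $\mathcal A_G$. Hence $\dim(\mathcal C^\ell\cap\mathcal Q)\le(\ell^2+1)\delta$.

Let $\mathcal Y_1\subseteq\mathcal C$ be spanned by the components of $\mathcal C^\ell\cap\mathcal Q$. By (7) and Lemma 10,
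$$\dim\mathcal Y_1^{[e]}\le(D_1-1)e.$$
Lemma 9 applies to $\Pi\mathcal Y_1$, so $V_{D_1}\Pi$ is injective on $\mathcal Y_1$. Equivalently, $f\mapsto fU$ is injective on the space of row vectors $\mathcal F=\{f\in K^k:fG\in\mathcal Y_1\}$.

We can therefore solve, column by column, for a matrix $Z_2$ supported on the columns $J_0$ such that $fUZ_2=fZ_1$ for all $f\in\mathcal F$.

Let $(f_\alpha)$ be in the left kernel of $\mathcal A_{G+UZ_2}$. The columns outside $J_0$ are those of $G$, so $(f_\alpha G)\in\mathcal Q$. Thus every $f_\alpha$ lies in $\mathcal F$, with scalars extended. Then $(f_\alpha)$ is also in the left kernel of $\mathcal A_{G+Z_1}$, so it is zero.

**Step 3. Some $G+U\Xi V$ is good.**

Put
$$\mathcal H=\{y\in K^n:Gy\in\operatorname{col}(U)\}=\mathcal C^\perp+\operatorname{row}(V_{D_1}\Pi).$$
Let $\mathcal Y_2$ be spanned by the components of $\mathcal H^\ell\cap\mathcal W$. It is supported on at most $k\ell\le N$ coordinates.

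The space $(\mathcal C^\perp)^\ell\cap\mathcal W=\ker\mathcal A_G$ has dimension at most $\delta$. So (7) with $\mathcal H_0=\mathcal C^\perp$, together with Lemma 10, gives
$$\dim\mathcal Y_2^{[e]}\le(D_2-1)e.$$
By Lemma 9, $V$ is injective on $\mathcal Y_2$. Choose $\Xi$ so that $\Xi V$ and $Z_2$ agree on $\mathcal Y_2$.

Let $(y_\alpha)$ be in the kernel of $\mathcal A_{G+U\Xi V}$. Every $Gy_\alpha$ lies in $\operatorname{col}(U)$, so every $y_\alpha$ lies in $\mathcal Y_2$, with scalars extended. Then $(y_\alpha)$ is also in the kernel of $\mathcal A_{G+UZ_2}$, so it is zero. ∎

### 4.3 Proof of Theorem 4

By Proposition 11, $\det\mathcal A_{G+U\Xi V}$ is a nonzero polynomial over $K$ in the $n_1n_2$ entries of $\Xi$. Each entry multiplies a matrix of rank at most $\ell$. So the polynomial has degree at most $\ell$ in each entry.

Let $\xi$ have degree $(\ell+1)^{n_1n_2}$ over $K$. Set the entries of $\Xi$ equal to $\xi^{(\ell+1)^i}$ for $0\le i<n_1n_2$. Distinct monomials become distinct powers of $\xi$ below its degree, so the determinant is nonzero.

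This choice of $\Xi$ does not depend on $W$. Lemma 7 now gives an $(\ell,T)$-generic matrix over an extension of $\mathbb F$ of degree
$$N(\ell+1)^{n_1n_2}=O_{\ell,T}(k).$$
In fixed characteristic, field extensions and normal bases can be found in deterministic polynomial time [Sh, Le]. The remaining steps are linear algebra. ∎

## 5. Proofs of Theorems 1 and 2

### Tensor codes

Let $H$ be the $a\times m$ matrix of column checks and $G$ the $b\times n$ matrix of row checks. For a set $S$ of cells, let $S^{(j)}\subseteq[m]$ be its part in column $j$. Let $\nu_S(H,G)$ be the dimension of the space of tensor codewords supported on $S$. If $H$ is over $\mathbb F$, then
$$\nu_S(H,G)=\sum_j\dim W_j-\operatorname{rk}(W,G),\qquad W_j=\{v\in\ker H:\operatorname{supp}v\subseteq S^{(j)}\}.\tag{8}$$
This pattern has at most $2^m$ types. Let $G$ be the $(m,2^m)$-generic matrix of Theorem 4. Then $\nu_S(H,G)$ equals its value for generic row checks, for every $S$ and every $H$ over $\mathbb F$.

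It remains to choose $H$. Let $\nu_S^*$ be the value when both $H$ and $G$ are generic. This is the minimum possible value.

With generic row checks, $\nu_S$ depends on $S$ only through the multiset $\{S^{(j)}\}$. There are at most $(n+1)^{2^m}$ such multisets. For a representative $S$ of each, take a nonzero minor of order $|S|-\nu_S^*$ of the generic parity check matrix restricted to $S$. View this minor as a polynomial in the row checks, and pick one nonzero coefficient.

The product of these coefficients is a nonzero polynomial in $H$ of degree at most $mn(n+1)^{2^m}$. Choose $|\mathbb F|=n^{O_m(1)}$ larger than this degree and larger than $Cn$. Then some $H$ over $\mathbb F$ has $\nu_S(H,G)=\nu_S^*$ for all $S$.

We find such an $H$ by trying all $|\mathbb F|^{am}$ matrices and minimizing the sum of $\nu_S(H,G)$ over the representatives. The resulting code is MR, and its field $K_1$ has size $|\mathbb F|^{O_m(b)}=n^{O_m(b)}$.

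### Global checks

We add Moore rows, as in [HPYW]. Let $K_2/K_1$ have degree $d=m(bm+h)$. Using Vandermonde vectors, label the cells by elements $\lambda_{ij}\in K_2$ so that any $d$ labels are independent over $K_1$. Add the checks
$$\sum_{i,j}\lambda_{ij}^{|K_1|^e}x_{ij}=0\qquad(0\le e<h).$$

Suppose some grid code corrects $S$. Then $\nu_S^*\le h$. By (8), at most $bm+h$ of the $W_j$ are nonzero. So the tensor codewords supported on $S$ together involve at most $d$ cells.

The map $x\mapsto\sum\lambda_{ij}x_{ij}$ therefore sends a $K_1$-basis of these codewords to at most $h$ elements that are independent over $K_1$. Their Moore matrix has full column rank, so our code corrects $S$. This proves Theorem 1. ∎

### Higher-order MDS codes

Take $|\mathbb F|=O_\ell(n)$ and an $(\ell,2^\ell)$-generic $k\times n$ matrix $G$. Patterns with a single one-dimensional type show that $G$ is MDS.

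Let $\pi:\mathbb F^\ell\to\mathbb F^\ell$ be a linear map with kernel $\langle\mathbf 1\rangle$. Given sets $S_1,\dots,S_\ell$ of size at most $k$, put $W_j=\langle\pi\mathbf e_\alpha:j\in S_\alpha\rangle$. Apply $\pi\otimes I$ to $\bigoplus_\alpha\mathbf e_\alpha\otimes G_{S_\alpha}$. The kernel is $\mathbf 1\otimes\bigcap_\alpha G_{S_\alpha}$, so
$$\dim\bigcap_\alpha G_{S_\alpha}=\sum_\alpha|S_\alpha|-\operatorname{rk}(W,G).$$
This is the generic value. Thus $G$ generates an $\mathrm{MDS}(\ell)$ code over a field of size $n^{O_\ell(k)}$.

For the bound $n^{O_\ell(n-k)}$, use the tensor code above with $m=\ell$, $a=1$ and $b=n-k$. We may take $H$ to be the all-ones row, since rescaling the rows of the array turns a generic check into this one. By (E1), the row code is $\mathrm{MDS}(\ell)$.

Part 2 of Theorem 2 follows from part 1 and (E2) by taking duals. ∎

## 6. Proof of Theorem 3

Here $p=2$. We keep the extension degree $N$ constant and use many conjugacy classes.

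### The construction

Let $\kappa$ and $Q$ be the least numbers of the form $2^{2^i}$ with $\kappa\ge L^2$ and $Q\ge16\kappa^2L/\varepsilon$. Assume $n\ge Q$, and put $N=Q-1$.

Let $e$ be the least odd positive integer with $g:=2^e-1\ge2\kappa n/Q$. Then $\gcd(g,N)=1$ and $g\le16\kappa n/Q$. In particular, $s:=\kappa g$ satisfies $sL\le\varepsilon n$.

Let $\mathbb F=\mathbb F_{Q^e}$, and let $K/\mathbb F$ have degree $N$. Then
$$|K|=(g+1)^{N\log_2Q}\le n^{\mathrm{poly}(L/\varepsilon)}.$$
Use the classes $\eta\in\mathbb F_{2^e}^*$. They have distinct $N$-th powers.

By the normal basis theorem, every $\omega\in\mathbb F_Q^*$ is an eigenvalue of $\sigma$ on $K$. So for each $x=\eta\omega$ there is a nonzero $v_x\in K_\eta$ with $tv_x=xv_x$. These $gN$ eigenvalues are distinct, so the vectors $v_x$ form an $\mathbb F$-basis of $\mathcal V$.

For each $\eta$ and each additive coset $\Sigma\ne\mathbb F_\kappa$ of $\mathbb F_\kappa$ in $\mathbb F_Q$, form the block $\{\eta\omega:\omega^g\in\Sigma\}$. The blocks are disjoint and have size $\kappa$. There are $g(Q/\kappa-1)\ge n$ of them. Choose $n$ blocks $\Omega_1,\dots,\Omega_n$ and put
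$$\beta_j=\sum_{x\in\Omega_j}v_x .$$

Our code is $\{(f\beta_j)_j:f\in R,\ \deg f<k\}$. The $\beta_j$ are independent over $\mathbb F$. So this is a linearized Reed–Solomon code, and hence an $[n,k]$ MDS code [MP, GG].

The polynomial $\Lambda=t^{g\kappa}+t^g$ is constant on every block, as in the construction of Tamo and Barg [TB]. Thus $\Lambda\beta_j\in\mathbb F\beta_j$, and $M\Lambda\subseteq M$ for every pattern. No automorphism $t\mapsto\omega t$ with $1\ne\omega\in\mathbb F_Q^*$ fixes $\Lambda$, so $\mathbb F(t^N,\Lambda)=\mathbb F(t)$. Proposition 6 therefore applies with $u=1$ and $s=\kappa g$.

### The list-decoding bound

We use a minimal bad sublist as in [AGL], and a partition by a flag as in [CZ].

Let $f_0,\dots,f_L$ be distinct messages and let $y$ be a word. Put
$$S_j=\{\alpha:f_\alpha\beta_j=y_j\},\qquad \operatorname{wt}(I)=\sum_j\max(|S_j\cap I|-1,0),\qquad k'=k+sL/2.$$
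We claim that $\operatorname{wt}(I)<k'(|I|-1)$ whenever $I\subseteq\{0,\dots,L\}$ and $|I|\ge2$. The claim bounds the total number of agreements by less than $n+Lk'$. The sum of the distances then exceeds $L(n-k')$, which proves the theorem.

Suppose the claim fails, and relabel a minimal counterexample as $I=\{0,\dots,\ell\}$. Put $\mathbf e_0=0$ and
$$W_j=\langle\mathbf e_\alpha-\mathbf e_{\alpha'}:\alpha,\alpha'\in S_j\cap I\rangle\subseteq\mathbb F^\ell.$$
Then $(f_1-f_0,\dots,f_\ell-f_0)$ is a nonzero element of $M_{<k}$. Take $B$ and $\mathcal Z$ from Proposition 6. Let $B_1,\dots,B_\ell$ be the columns of $B$, and put $B_0=0$. After relabeling, $B_1,\dots,B_r$ are independent over $\mathbb F(t)$.

Define the *level* of $\alpha\in I$ as the least $i\ge0$ with $B_\alpha\in\operatorname{span}_{\mathbb F(t)}(B_1,\dots,B_i)$. The levels partition $I$ into nonempty sets $I_0,\dots,I_r$. Let $\rho_j$ be the number of these sets that $S_j$ meets, minus one, with $\rho_j=0$ if it meets none. By minimality of $I$,
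$$\sum_j\rho_j=\operatorname{wt}(I)-\sum_i\operatorname{wt}(I_i)\ge k'\ell-k'(\ell-r)=k'r.\tag{9}$$

For $\alpha$ of level $i\ge1$, let $\Delta_\alpha$ be the determinant of $(B_1,\dots,B_r)$ with $B_i$ replaced by $B_\alpha$. Their product $\Delta$ is nonzero and has degree at most $\ell\operatorname{ht}B$.

Suppose $\Delta(x)\ne0$. Then $B_1(x),\dots,B_r(x)$ is a basis. By Cramer's rule, the last nonzero coordinate of $B_\alpha(x)$ in this basis is at the level of $\alpha$, and $B_\alpha(x)=0$ at level zero. Points of distinct levels are therefore affinely independent. Hence $\dim B(x)W_j\ge\rho_j$.

We have $(Bw)\beta_j=\sum_{x\in\Omega_j}B(x)w\;v_x$, and the blocks are disjoint. So
$$\dim\mathcal Z\ge\sum_j\max_{x\in\Omega_j}\dim B(x)W_j.$$
At most $\ell\operatorname{ht}B/\kappa$ blocks consist entirely of roots of $\Delta$, and each has $\rho_j\le\ell$. Since $\kappa\ge\ell^2$, inequality (9) gives $\dim\mathcal Z\ge k'r-\operatorname{ht}B$. Now (3) yields
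$$k'r\le rk-1+s\binom r2<r\Big(k+\frac{sL}2\Big)=k'r,$$
a contradiction. ∎
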